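\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\supp}{supp}
\newcommand{\rrm}{r_{\Rm}}

\newtheorem*{QuestionA}{Question 1}
\newtheorem*{QuestionB}{Question 2}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title[Sharp curvature estimates for Ricci flows]{Sharp curvature estimates for Ricci flows with bounded scalar curvature in all dimensions}
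\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the time-slices of a Ricci flow with bounded scalar curvature and entropy satisfy uniform local bounds on the Riemannian curvature in $L^2$ and on the Ricci curvature in $L^4$, in every dimension. The region where the curvature radius is less than $s$ has volume $O(s^4)$, and the singular sets of limit spaces are $(n-4)$-rectifiable with locally finite measure. The curvature bounds were previously known with a loss in the exponent, or in dimensions $n\le 7$.

The main new ingredient is that every time-slice is conformal, by a factor arbitrarily close to $1$, to a metric with a uniform lower bound on the Ricci curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Introduction}
The regularity theory of non-collapsed Einstein manifolds reached its optimal exponents in two stages. Cheeger and Naber \cite{CN15} showed that limits of such manifolds are smooth outside a set of codimension $4$, and that the curvature is bounded in $L^p$ for $p<2$. Jiang and Naber \cite{JN} then obtained the endpoint $p=2$ and proved that the singular set is $(n-4)$-rectifiable, with locally finite measure.

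For Ricci flows with bounded scalar curvature, the first stage is due to Bamler \cite{Bam18}, building on his work with Zhang \cite{BZ1,BZ2}. Under a lower entropy bound, he showed that time-slices subconverge to spaces with singularities of codimension $4$. He also proved that for every $\eps>0$ the curvature radius satisfies
\begin{equation}\label{eq:Bamler}
 \int_{B(x,t,r)} \rrm^{-4+2\eps}\,dg_t\le C_\eps\, r^{n-4+2\eps},
\end{equation}
so that $\Rm$ is bounded in $L^{2-\eps}$. This leaves two questions.

\begin{QuestionA}
Is the curvature of the time-slices uniformly bounded in $L^2$?
\end{QuestionA}

\begin{QuestionB}
Is the singular set of a limit space $(n-4)$-rectifiable, with locally finite $(n-4)$-dimensional measure?
\end{QuestionB}

In dimension $4$, Question 1 was answered by Bamler and Zhang \cite{BZ1} and by Simon \cite{Sim}, using the Gauss--Bonnet formula. For K\"ahler--Ricci flows on Fano manifolds, a global $L^2$-bound follows from Chern--Weil theory, and Tian and Zhang \cite{TZ} bounded $\Ric$ in $L^4$. The best general result that we know of is due to Huang and Zhang \cite{HZ}, who bound $\Rm$ in $L^2$ and $\Ric$ in $L^4$ for $n\le7$, and who ask Question 1 in all dimensions. They extend the method of \cite{JN} to manifolds with $\Ric\in L^p$, $p>n/2$. Since \eqref{eq:Bamler} supplies such a bound only for $p<4$, their argument stops at dimension $7$.

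We answer both questions affirmatively in all dimensions. We do not extend the theory of lower Ricci bounds to a weaker hypothesis. Instead, we change the metric so that the existing theory, in particular the work of Cheeger, Jiang and Naber \cite{CJN}, applies as it stands.

Two related developments, which we do not use, should be mentioned. Without a scalar curvature bound, Bamler \cite{Bam20} has developed a structure theory for limits of flows, and Fang and Li \cite{FL} have obtained sharp estimates for it in dimension $4$. According to the recent preprints \cite{OA1,OA2}, finite-time singularities with bounded scalar curvature do not occur in dimension $4$, but do occur in high dimensions.

\subsection{Statement of the main results --- Estimates on time-slices}
Our notation is explained in section~\ref{sec:term}. The first theorem is the endpoint version of \cite[Theorem~1.7]{Bam18}, under the same assumptions.

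\begin{Theorem}[Sharp curvature bounds]\label{Thm:main}
Given $n\ge4$ and $A<\infty$, there is a constant $C=C(n,A)$ with the following property. Suppose that $(M,(g_t)_{t\in[-2,0]})$ is a Ricci flow on a closed $n$-manifold with
\begin{enumerate}[label=(\roman*)]
\item $R\le A$ on $M\times[-2,0]$,
\item $\nu[g_{-2},4]\ge-A$.
\end{enumerate}
Then for all $(x,t)\in M\times[-1,0]$ and $0<r,s\le1$:
\begin{enumerate}[label=(\alph*)]
\item $\big|\{\rrm(\cdot,t)<sr\}\cap B(x,t,r)\big|_t\le Cs^4r^n$.
\item $\displaystyle\int_{B(x,t,r)}\big(|{\Rm}|^2+|{\Ric}|^4+|\nabla{\Ric}|^2\big)\,dg_t\le Cr^{n-4}$.
\end{enumerate}
\end{Theorem}

Assertion (a) and the exponent of $\Rm$ in (b) are optimal. Indeed, consider the product of a flat $T^{n-4}$ with a Ricci flat Kummer surface whose Eguchi--Hanson regions have size $a\to0$. These static flows satisfy (i) and (ii) uniformly. They have $|\{\rrm<s\}|\ge cs^4$ for $Ca\le s\le1$, and $\int|{\Rm}|^p\ge ca^{4-2p}$. Also $\int\rrm^{-4}\ge c\log(1/a)$, so \eqref{eq:Bamler} itself is false for $\eps=0$. The shrinking flow on $S^2\times T^{n-2}$ shows that (i) cannot be dropped. We do not know whether the exponent of $\Ric$ is optimal.

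Theorem~\ref{Thm:main} rests on the following result.

\begin{Theorem}[Conformal lower Ricci bound]\label{Thm:conf}
Given $n\ge4$, $A<\infty$ and $\eps>0$, there is a constant $C=C(n,A,\eps)$ with the following property. For every flow as in Theorem~\ref{Thm:main} and every $t\in[-1,0]$, there is a function $u\in C^\infty(M)$ with $|u|\le\eps$ such that $\td g=e^{2u}g_t$ satisfies
\[ \Ric_{\td g}\ge-C\,\td g . \]
\end{Theorem}

\subsection{Statement of the main results --- Structure of limits}
The next theorem sharpens the compactness theorem \cite[Theorem~1.4]{Bam18}.

\begin{Theorem}[Structure of limit spaces]\label{Thm:limit}
Let $(X,d,\RR,g)$ be a pointed limit of time-$0$ slices of flows as in Theorem~\ref{Thm:main}, with $n$ and $A$ fixed, and let $\Sing=X\setminus\RR$.
\begin{enumerate}[label=(\alph*)]
\item Both estimates of Theorem~\ref{Thm:main} hold on $\RR$. Moreover, $\HH^{n-4}(\Sing\cap B(x,r))\le C(n,A)r^{n-4}$ for $x\in X$ and $r\le1$.
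\item For every $\eps>0$, the space $(X,d)$ is $e^\eps$-bi-Lipschitz to a non-collapsed limit of $n$-manifolds with a uniform lower Ricci bound.
\item $\Sing=\Sing^{n-4}$. Each stratum $\Sing^k$ is $k$-rectifiable, and at $\HH^k$-almost every point of $\Sing^k$ all tangent cones are $k$-symmetric.
\item At $\HH^{n-4}$-almost every point of $\Sing$, the tangent cone is unique and isometric to $\IR^{n-4}\times C(S^3/\Gamma)$, for a nontrivial finite group $\Gamma\subset O(4)$ acting freely on $S^3$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}[Finite-time singularities]\label{Cor:finite}
Let $(g_t)_{t\in[0,T)}$, $T<\infty$, be a Ricci flow on a closed manifold $M$ of dimension $n\ge4$.
\begin{enumerate}[label=(\alph*)]
\item If $R$ is bounded, then $\int_M(|{\Rm}|^2+|{\Ric}|^4)\,dg_t$ is bounded. The singular set of the time-$T$ limit from \cite[Theorem~1.1]{Bam18} is $(n-4)$-rectifiable and has finite $\HH^{n-4}$-measure.
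\item If $(T-t)R$ is bounded, then the metrics $(T-t)^{-1}g_t$, $t\ge T/2$, satisfy the conclusions of Theorems~\ref{Thm:main} and \ref{Thm:conf} with uniform constants. Theorem~\ref{Thm:limit} applies to the limiting singular solitons from \cite[Theorem~1.2]{Bam18}.
\end{enumerate}
\end{Corollary}

By Perelman's estimate (see \cite{ST}), part (b) covers the K\"ahler--Ricci flow in the anticanonical class of a Fano manifold.

\subsection{Outline of the proof}
A bound on the scalar curvature gives $|{\Ric}|\le C\rho^{-1}$, where $\rho=\min\{\rrm,1\}$. To prove Theorem~\ref{Thm:conf}, it therefore suffices to find a uniformly bounded function $v$ with
\[ (n-2)\nabla^2v+(\triangle v)g\ge(\rho^{-\gamma}-C)g \]
for some $\gamma>1$. On a Ricci flat cone, the function $h^{2-\gamma}$, where $h$ is the distance to the spine, solves the corresponding inequality with $h$ in place of $\rho$ if $\gamma$ is close to $1$. We do not glue these model solutions. We pass by the Hahn--Banach theorem to a dual estimate for measures, and prove that estimate by a blow-up argument with an induction on the pointed entropy. Away from the spine of the blow-up limit the entropy has dropped and the induction applies. Near the spine, $h^{2-\gamma}$ serves as a test function.

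Local conformal deformations that increase the Ricci curvature go back to Aubin \cite{Aub} and Ehrlich \cite{Ehr}, and Step~1 in section~\ref{sec:conf} is a dual form of their device. Carron, Mondello and Tewodrose \cite{CMT} use a conformal change together with a weight to turn a Kato bound into a Bakry--\'Emery bound with dimension parameter larger than $n$. For the application of \cite{CJN} we need the unweighted Ricci tensor. The combination of a monotone quantity with cone splitting follows \cite{CN13}.

Given Theorem~\ref{Thm:conf}, the neck decomposition of \cite{CJN} produces $(n-4)$-dimensional measures of bounded total mass that charge every region of high curvature. This yields Theorem~\ref{Thm:main}(a). For (b), we bound $|{\Rm}|^2$ \emph{linearly} by the average drop of Perelman's entropy with respect to these measures, and then sum over scales. This step is modeled on the curvature estimates on necks in \cite{JN} and on the sharp cone splitting in \cite{CJN}, but it needs no superconvexity estimate.

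Sections~\ref{sec:term} and \ref{sec:prelim} contain the notation and the results that we quote. Section~\ref{sec:cone} treats cone points, section~\ref{sec:conf} the conformal deformation, and section~\ref{sec:meas} the measures and the entropy drop. The proofs are completed in section~\ref{sec:proofs}.

\section{Terminology and conventions}\label{sec:term}

\subsection{Terminology}
The \emph{curvature radius} $\rrm(x,t)$ is the supremum of all $r$ for which $|{\Rm}|<r^{-2}$ on the time-$t$ ball $B(x,t,r)$. It is $1$-Lipschitz in $x$. We write $|\cdot|_t$ for the volume at time $t$. Perelman's functional is
\[ \mathcal W[g,f,\tau]=\int_M\big(\tau(|\nabla f|^2+R)+f-n\big)(4\pi\tau)^{-n/2}e^{-f}dg . \]
Its infimum over $0<\tau<\tau_0$ and over all $f$ with $\int(4\pi\tau)^{-n/2}e^{-f}dg=1$ is denoted by $\nu[g,\tau_0]$.

A \emph{singular space} $(X,d,\RR,g)$ in the sense of \cite{Bam18} is in particular a proper metric space that is the completion of an open dense subset $\RR$, a connected Riemannian $n$-manifold. We put $\Sing=X\setminus\RR$. In the definition of $\rrm$ on $X$ only balls inside $\RR$ are allowed, so that $\Sing=\{\rrm=0\}$.

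A pointed metric space is \emph{$k$-symmetric} if it is isometric to a metric cone $\IR^k\times C(Y)$, based at the vertex $(0,o)$. We call $\IR^k\times\{o\}$ its \emph{spine}. A ball $B(y,s)$ is \emph{$(k,\eta)$-symmetric} if it receives a pointed $\eta s$-Gromov--Hausdorff approximation from the $s$-ball about the vertex of such a cone. The image of the spine is then an \emph{approximate spine}. The stratum $\Sing^k$ consists of the points at which no tangent cone is $(k+1)$-symmetric.

\subsection{Conventions}
We fix $n\ge4$ and $A\ge1$. Constants may depend on them without mention. Let $\FF$ be the class of Ricci flows $(M,(g_t)_{t\in[-2,0]})$ on closed connected $n$-manifolds with
\[ |R|\le1,\qquad \nu[g_{-2},4]\ge-A . \]
By the monotonicity of $\nu$, this class is preserved by the rescalings $g_t\mapsto r^{-2}g_{r^2t}$, $r\le1$, followed by restriction to $[-2,0]$.

For a flow as in Theorem~\ref{Thm:main}, the maximum principle gives $R\ge-n$ for $t\ge-3/2$. So if $t\in[-1,0]$ and $\lambda=n+A$, then the flow $t'\mapsto\lambda g_{t+t'/\lambda}$ belongs to $\FF$. It is therefore enough to treat the time-$0$ slices of flows in $\FF$. \emph{Unless a time is specified, all quantities refer to $g=g_0$.} We write
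\[ \rho_r=\min\{\rrm,r\},\qquad\rho=\rho_1,\qquad d_y=d(y,\cdot). \]

\section{Preliminaries}\label{sec:prelim}

\subsection{Estimates for flows with bounded scalar curvature}
We write the heat kernel of the flow as
\[ K(x,0;p,-\tau)=(4\pi\tau)^{-n/2}e^{-f_x(p,\tau)}. \]
The following facts are contained in \cite[Propositions 3.1--3.4, 3.6 and Theorem 1.7]{Bam18}, combined with Shi's estimates.

\begin{Proposition}[Basic estimates]\label{Prop:basic}
There are $\eps_0>0$ and $C,C_l<\infty$ such that every flow in $\FF$ satisfies the following for $x\in M$ and $0<r,\tau\le1$.
\begin{enumerate}[label=(\alph*)]
\item $C^{-1}r^n\le|B(x,r)|\le Cr^n$.
\item For $-\eps_0\rho(x)^2\le t\le0$ and $l\ge0$,
\[ |\nabla^l{\Rm}|(x,t)\le C_l\rho(x)^{-2-l},\qquad|\nabla^l{\Ric}|(x,t)\le C_l\rho(x)^{-1-l}. \]
\item $-C\le f_x(p,\tau)\le C+Cd^2(x,p)/\tau$ whenever $d(x,p)\le1$.
\item $\int_{B(x,r)}\rho_r^{-2}\,dg\le Cr^{n-2}$.
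\end{enumerate}
\end{Proposition}

By (a) and (d), we can fix $\sigma\in(0,\frac12)$ such that every ball $B(x,r)$, $r\le1$, contains a point with $\rho_r\ge2\sigma r$.

For $0<r\le1$ define the scale invariant quantity
\[ \Theta(x,r)=-\mathcal W[g_{-r^2},f_x(\cdot,r^2),r^2]. \]
By \cite{Per}, we have $0\le\Theta\le A$, and for $s\le r$
\begin{equation}\label{eq:entropy}
\Theta(x,r)-\Theta(x,s)=\int_{s^2}^{r^2}\!\!\int_M2\tau\Big|{\Ric}+\nabla^2f_x-\frac{g_{-\tau}}{2\tau}\Big|^2K(x,0;\cdot,-\tau)\,dg_{-\tau}\,d\tau .
\end{equation}

\subsection{Limit spaces}
A \emph{blow-up sequence} is a sequence of pointed flows $(M_i,r_i^{-2}g^i_{r_i^2t},x_i)$, where $(M_i,g^i_t)\in\FF$ and $r_i\to0$. When we work with such a sequence, $d$, $\rho$, $f$ and $\Theta$ refer to the rescaled flows. Proposition~\ref{Prop:basic}(b) then becomes
\begin{equation}\label{eq:Ricsmall}
|\nabla^l{\Ric}|(p,t)\le C_l\,r_i\,\rho(p)^{-1-l}\qquad\text{for }-\eps_0\rho(p)^2\le t\le0 .
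\end{equation}

\begin{Proposition}[Compactness, {\cite[Theorem 1.4, Proposition 4.1]{Bam18}}]\label{Prop:cpt}
The pointed time-$0$ slices of a sequence in $\FF$ subconverge, in the Gromov--Hausdorff sense, to a singular space $(X,d,\RR,g,x)$ such that:
\begin{enumerate}[label=(\alph*)]
\item The convergence is smooth on $\RR$, via embeddings $\Phi_i$ of an exhaustion of $\RR$. The functions $\rho$ converge locally uniformly. For fixed $s,D>0$ and large $i$, the image of $\Phi_i$ contains $B(x_i,D)\cap\{\rho\ge s\}$.
\item For every ball $B$ and $p<4$ we have $|\{\rho<s\}\cap B\cap\RR|=O(s^p)$. The Hausdorff dimension of $\Sing$ is at most $n-4$.
\item A point is regular if and only if the volume ratio of small balls about it tends to the Euclidean one.
\item For a blow-up sequence, $\Ric=0$ on $\RR$, and every $p\in\RR$ is joined to almost every point of $\RR$ by a minimizing geodesic inside $\RR$.
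\end{enumerate}
\end{Proposition}

Here (c) follows from what is called $Y$-regularity in \cite{Bam18}, and (d) from mildness. We realize the convergence inside one proper metric space, in which $\Phi_i\to\operatorname{id}$ locally uniformly. Neighborhoods of subsets of $X$ are taken in that space.

\begin{Lemma}[Singular sets of cones]\label{Lem:dim}
The set $\Sing$ is invariant under homotheties between open subsets of $X$. Suppose that a ball of $X$ is isometric to a ball about the vertex of $\IR^k\times C(Y)$. If $k\ge n-3$, then it contains no singular point. If $k=n-4$, then its singular points lie on the spine.
\end{Lemma}

\begin{proof}
By Proposition~\ref{Prop:cpt}(b), the volume measure on $X$ is $\HH^n$. So the first claim follows from Proposition~\ref{Prop:cpt}(c). In the other two cases, small translations and dilations of an offending point would sweep out a subset of $\Sing$ of dimension at least $n-3$.
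\end{proof}

\subsection{Lower Ricci curvature bounds}
We quote two results of Cheeger, Jiang and Naber.

\begin{Theorem}[Stratification, {\cite[Theorem 1.12]{CJN}}]\label{Thm:strat}
In a non-collapsed limit of $n$-manifolds with a uniform lower Ricci bound, $\Sing^k$ is $k$-rectifiable, and at $\HH^k$-almost every point of $\Sing^k$ all tangent cones are $k$-symmetric.
\end{Theorem}

The second result combines the Neck Decomposition Theorem and the Neck Structure Theorem of \cite[section~2]{CJN}. We state it for smooth manifolds and $k=n-4$, and list only those properties of neck regions \cite[Definition~2.4]{CJN} that we need. Below, $\tau_n<10^{-10}$ is a dimensional constant.

\begin{Theorem}[Neck decomposition]\label{Thm:neck}
Let $\mathrm v,\eta>0$ and $\delta\le\delta(n,\mathrm v,\eta)$. Consider a closed $n$-manifold with $\Ric\ge-(n-1)\delta^2$ whose unit balls have volume greater than $\mathrm v$. Up to a null set, each unit ball is contained in a countable union
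\[ \bigcup_a\big(\NN_a\cap B(x_a,r_a)\big)\cup\bigcup_bB(x_b,r_b),\qquad\NN_a=B(x_a,2r_a)\setminus\bigcup_{y\in\CC_a}\ov B(y,r_y), \]
where $r_a,r_b\le1$. With $C=C(n,\mathrm v,\eta,\delta)$, the following holds.
\begin{enumerate}[label=(\alph*)]
\item $\sum_ar_a^{n-4}+\sum_br_b^{n-4}\le C$, and each $B(x_b,2r_b)$ is $(n-3,2\eta)$-symmetric.
\item The set $\CC_a$ is finite and contains $x_a$. The radii $r_y$ are positive, and the balls $B(y,\tau_n^2r_y)\subset B(x_a,2r_a)$ are disjoint.
\item If $y\in\CC_a$ and $r_y\le s\le2r_a$, then $B(y,s)$ is $(n-4,\delta^2)$-symmetric.
\item If in addition $B(y,2s)\subset B(x_a,2r_a)$, then the approximate spine of $B(y,s)$ lies within distance $\tau_ns$ of $\CC_a$, and
\[ C^{-1}s^{n-4}\le\sum_{y'\in\CC_a\cap B(y,s)}r_{y'}^{n-4}\le Cs^{n-4}. \]
\end{enumerate}
\end{Theorem}

The radii $r_y$ are bounded below on a given closed smooth manifold, because in a neck region no ball $B(y,s)$ with $r_y\le s\le r_a$ is $(n-3,\eta)$-symmetric. This is why $\CC_a$ is finite.

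\section{Cone points of blow-up limits}\label{sec:cone}

In this section $X$ is the limit of a blow-up sequence. We call $y\in X$ a \emph{cone point} if $d_y^2$ is smooth on $\RR$ and $\nabla^2d_y^2=2g$ there.

\begin{Lemma}[Entropy pinching]\label{Lem:cone}
Suppose that $y_i\to y$, $s_i\to0$ and $\Theta(y_i,1)-\Theta(y_i,s_i)\to0$. Then $y$ is a cone point. Moreover, along a subsequence, for each connected open $\Omega\Subset\RR$ there is a $\tau_\Omega>0$ such that $\nabla f_{y_i}\to\nabla d_y^2/4\tau$ smoothly on $\Omega\times(0,\tau_\Omega)$.
\end{Lemma}

\begin{proof}
By \eqref{eq:Ricsmall}, the flows converge smoothly to the constant flow $g$ on some $\Omega\times[-\tau_\Omega,0]$. By Proposition~\ref{Prop:basic}(c), interior parabolic estimates and a diagonal argument, we may assume that $f_{y_i}\to f$ smoothly on $\Omega\times(0,\tau_\Omega)$ for every $\Omega$. From \eqref{eq:entropy} and the conjugate heat equation we get
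\[ \nabla^2f=\frac g{2\tau},\qquad\partial_\tau f=\triangle f-|\nabla f|^2-\frac n{2\tau}=-|\nabla f|^2 . \]
Put $b=4\tau^2|\nabla f|^2$. Then $\nabla b=4\tau\nabla f$, so $\nabla^2b=2g$ and $|\nabla b|^2=4b$. Since $\partial_\tau\nabla f=-\nabla f/\tau$, the function $b$ does not depend on $\tau$, and $f-b/4\tau$ is constant. Hence $b=\lim_{\tau\to0}4\tau f$ is defined on all of $\RR$, and $b\le Cd_y^2$ by Proposition~\ref{Prop:basic}(c).

Integrating $\nabla^2b=2g$ along a minimizing geodesic in $\RR$ from $p$ to $q$ gives
\[ |b(q)-b(p)-d^2(p,q)|\le2\sqrt{b(p)}\,d(p,q). \]
By Proposition~\ref{Prop:cpt}(d) and continuity, this holds for all $p,q\in\RR$. Letting $p\to y$ shows that $b=d_y^2$.
\end{proof}

\begin{Lemma}[Cone splitting]\label{Lem:split}
Let $F\subset X$ be a nonempty set of cone points. Then there are a Lipschitz map $z=(z_1,\dots,z_k):X\to\IR^k$ and a continuous function $h\ge0$ such that:
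\begin{enumerate}[label=(\alph*)]
\item For all $y\in F$ we have $h(y)=0$ and $d_y^2=h^2+|z-z(y)|^2$.
\item On $\RR$, the fields $\nabla z_j$ are parallel, orthonormal and orthogonal to $\nabla h^2$. Moreover, $|\nabla h^2|=2h$ and $\nabla^2h^2=2(g-\sum_jdz_j^2)$.
\item At each point of $\RR$, the vectors $\nabla z_j$ and $\nabla h^2$ lie in the span of $\{\nabla d_y^2:y\in F\}$.
\item If $F\subset\Sing$, then $k\le n-4$ and $\rho\le h$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $y_0\in F$. The functions $\ell_y=\frac12(d_{y_0}^2-d_y^2+d^2(y_0,y))$, $y\in F$, vanish at $y_0$ and have parallel gradients. Choose a basis $z_1,\dots,z_k$ of their span with orthonormal gradients. The function $\langle\nabla d_{y_0}^2,\nabla z_j\rangle-2z_j$ has zero gradient and tends to $0$ at $y_0$, so it vanishes. Since $|\nabla d_{y_0}^2|=2d_{y_0}$, this gives $|z|\le d_{y_0}$. Define $h^2=d_{y_0}^2-|z|^2$. Then (b) and (c) follow by differentiation.

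For $y\in F$ write $\ell_y=w\cdot z$ with $w\in\IR^k$. Evaluating the constant $|\nabla\ell_y|$ at points tending to $y$ shows that $|w|=d(y_0,y)$. Hence $d_y^2=h^2+|z-w|^2$, and evaluating at $y$ proves (a).

For (d), let $w\in\IR^k$ be nonzero and let $\Psi^t$ be the local flow of the parallel field $\nabla(w\cdot z)$. It preserves $g$ and the volume. A trajectory that starts in $\{\rho>s\}$ and ceases to exist must run into $\Sing$, so it first spends time at least $s/|w|$ in $\{\rho<s\}$. By Fubini's theorem, the set of such initial points in a given ball, with lifetime below a given bound, has measure at most $Cs^{-1}|\{\rho<s\}\cap B\cap\RR|$ for a fixed larger ball $B$. This tends to $0$ with $s$. So almost every trajectory is complete.

By Proposition~\ref{Prop:cpt}(d) and Fubini's theorem, for almost every pair $(p,q)$ the points $\Psi^t(p)$ and $\Psi^t(q)$ are joined by a minimizing geodesic in $\RR$ for almost every $t$. Moving this geodesic by the flow shows that the Lipschitz function $t\mapsto d(\Psi^t(p),\Psi^t(q))$ has a local maximum at each such $t$. Hence this function is constant. It follows that $\Psi^1$ extends to an isometry $\Psi_w$ of $X$, with $z\circ\Psi_w=z+w$ and $h\circ\Psi_w=h$. We also put $\Psi_0=\operatorname{id}$.

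By Lemma~\ref{Lem:dim}, the points $\Psi_w(y_0)$ are singular. So $z$ maps $\Sing$ onto $\IR^k$, and $k\le n-4$. Finally, for any $p$, the point $\Psi_{-z(p)}(p)$ has distance $h(p)$ from $y_0\in\Sing$. Thus $\rho(p)\le d(p,\Sing)\le h(p)$.
\end{proof}

\section{The conformal deformation}\label{sec:conf}

\subsection{Statement of the dual estimate}
Fix
\[ \gamma=1+\tfrac1n,\qquad\alpha=2-\gamma=1-\tfrac1n . \]
For a $C^2$-function $\phi$, let
\[ \PP\phi=(n-2)\lambda_{\min}(\nabla^2\phi)+\triangle\phi \]
be the least eigenvalue of $(n-2)\nabla^2\phi+(\triangle\phi)g$. The operator $\PP$ is superadditive and positively homogeneous. If $G$ is convex and non-decreasing, then $\PP(G(\phi))\ge G'(\phi)\PP\phi$.

We call a pair $(\mu,\xi)$ of finite non-negative Borel measures on $M$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\int_M\PP\phi\,d\mu\le\int_M|\phi|\,d\xi\qquad\text{for all }\phi\in C^2(M).
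\end{equation}
In this case $(\mu,r^2\xi)$ is admissible for the metric $r^{-2}g$.

\begin{Proposition}[Non-concentration]\label{Prop:dual}
There is a constant $\Lambda_0<\infty$ such that for every flow in $\FF$ and every admissible pair,
\[ \int_M\rho^{-\gamma}\,d\mu\le\Lambda_0\big(\mu(M)+\xi(M)\big). \]
\end{Proposition}

\subsection{Proof of the dual estimate}
We say that a ball $B(x,r)$ \emph{has constant $\Lambda$} if all admissible pairs satisfy the scale invariant inequality
\begin{equation}\label{eq:local}
\int_{B(x,r)}\Big(\frac r{\rho_r}\Big)^\gamma d\mu\le\Lambda\Big(\mu\big(B(x,2r)\cap\{\rho_r\ge\sigma r\}\big)+r^2\xi\big(B(x,2r)\big)\Big).
\end{equation}
The \emph{level} of $B(x,r)$ is the supremum of $\Theta(\cdot,r)$ over $B(x,2r)$. If $s\le r$ and $B(y,2s)\subset B(x,2r)$, then the level of $B(y,s)$ is at most that of $B(x,r)$.

Call $\theta\in\IR$ \emph{good} if there are $\Lambda<\infty$ and $\ov r>0$ such that, for all flows in $\FF$, all balls of radius $\le\ov r$ and level $\le\theta$ have constant $\Lambda$. Negative numbers are good, since levels are non-negative. We show that every $\theta$ is good. The proposition then follows by taking $\theta=A$ and summing \eqref{eq:local} over a cover of $M$ by $\ov r$-balls whose doubles have bounded overlap.

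Suppose that the supremum $\theta_*$ of the good numbers is finite. Then for each $i$ there is a flow on some $M_i$ containing a ball of radius $\le1/i$ and level $\le\theta_*+1/i$ that does not have constant $i$. Balls of radius at most $\min_{M_i}\rho$ have constant $1$. So the radii of all such bad balls in $M_i$ have a positive infimum, and we can choose a bad ball $B(x_i,r_i)$ whose radius is less than twice this infimum. Rescale it to radius $1$, and pass to a blow-up limit $(X,x)$. After normalization, we have admissible pairs $(\mu_i,\xi_i)$ with
\begin{equation}\label{eq:norm}
\int_{B(x_i,1)}\rho^{-\gamma}d\mu_i=i,\qquad\mu_i\big(B(x_i,2)\cap\{\rho\ge\sigma\}\big)+\xi_i\big(B(x_i,2)\big)\le1 .
\end{equation}
By the choice of $r_i$,
\begin{equation}\label{eq:minimal}
B(y,\lambda)\text{ has constant $i$ whenever $\lambda\le\tfrac12$ and $B(y,2\lambda)\subset B(x_i,2)$.}
\end{equation}

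\medskip
\emph{Step 1. Every point of $\RR'=\RR\cap B(x,2)$ has a neighborhood on which the masses of the $\mu_i$ are bounded.}

The set $\RR'$ is connected: any two of its points can be joined to a regular point near $x$ by almost minimizing curves in $\RR$. Let $U\subset\RR'$ be the open set of points with the stated property. By \eqref{eq:norm} and the choice of $\sigma$, it is nonempty.

Let $p\in\RR'$ be in the closure of $U$. Choose $a>0$ small and $q\in U$ with $d(p,q)<a$, such that $\ov B(q,2a)\subset\RR'$ and $2a$ is less than the injectivity radius at $q$. Let $q_i\to q$, and choose $a'<a$ such that $\mu_i(B(q_i,a'))$ is bounded. Put $w=(4a^2-d_{q_i}^2)_+$ and $\phi=w^N$, $N\ge3$. For large $i$,
\[ \PP\phi\ge Nw^{N-2}\big(4(N-1)d_{q_i}^2-Cw\big), \]
with $C$ independent of $i$ and $N$. If $N$ is large, then $\PP\phi\ge w^{N-2}$ outside $B(q_i,a')$. Now \eqref{eq:adm} and \eqref{eq:norm} bound $\mu_i(B(q_i,a))$. So $p\in U$, and hence $U=\RR'$.

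Passing to a subsequence, we may assume that $\mu_i$ converges weakly on $\RR'$ to a Radon measure $\mu$.

\medskip
\emph{Step 2. The points where the level does not drop.}

Let $F$ be the set of $y\in\Sing\cap B(x,2)$ such that, for $y_i\to y$ and every small $s>0$, the levels of the balls $B(y_i,s)$ have limit superior at least $\theta_*$. By the monotonicity of the level, this condition does not depend on the choice of $y_i$, and $F$ is closed in $B(x,2)$.

If $y\in F$, then along a subsequence there are $y_i'\to y$ and $s_i\to0$ with $\Theta(y_i',s_i)\ge\theta_*-o(1)$. On the other hand, $\Theta(y_i',1)\le\theta_*+1/i$. So $y$ is a cone point by Lemma~\ref{Lem:cone}.

We claim that every compact set $Z\subset B(x,2)\setminus F$ has a neighborhood $U$ with
\begin{equation}\label{eq:offF}
\limsup_{i\to\infty}\int_U\rho^{-\gamma}d\mu_i<\infty .
\end{equation}
It suffices to consider $Z=\{p\}$. For regular $p$ this is Step~1. If $p$ is singular and $p_i\to p$, then there are $s>0$ and $\theta<\theta_*$ such that $\ov B(p,2s)\subset B(x,2)$ and $B(p_i,s)$ has level $\le\theta$ for large $i$. As $\theta$ is good and $r_i\to0$, these balls have a constant that is independent of $i$. The right-hand side of \eqref{eq:local} for $B(p_i,s)$ is bounded, by \eqref{eq:norm} and by Step~1 applied to the compact set $\ov B(p,2s)\cap\{\rho\ge\sigma s\}\subset\RR'$. This proves \eqref{eq:offF}. In particular, $\mu(Z\cap\RR)<\infty$.

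By \eqref{eq:norm} and \eqref{eq:offF}, the compact set $F_1=F\cap\ov B(x,1)$ is nonempty. Let $h$ and $k$ be given by Lemma~\ref{Lem:split} for the set $F$. Then $k\le n-4$, and $h\ge\rho>0$ on $\RR$. By Lemma~\ref{Lem:split}(b), the eigenvalues of $\alpha^{-1}h^\gamma\nabla^2h^\alpha$ are $0$, $1$ and $\alpha-1$, with multiplicities $k$, $n-k-1$ and $1$. Therefore
\begin{equation}\label{eq:model}
\PP(h^\alpha)=\alpha\big(n-k-1-(n-1)(1-\alpha)\big)h^{-\gamma}\ge h^{-\gamma}\qquad\text{on }\RR .
\end{equation}

\medskip
\emph{Step 3. For every $y\in F_1$ we have $\int_{B(y,1/8)\cap\RR}h^{-\gamma}d\mu<\infty$.}

Let $\psi$ be a smooth function of $d_y^2$ with values in $[0,1]$, equal to $0$ on $B(y,\frac18)$ and to $1$ outside $B(y,\frac14)$. Then $\PP(-\psi)\ge-C_1$ on $\RR$ for some $C_1>0$. For $\delta>0$, let $G$ be a smooth convex function with $G=0$ on $(-\infty,\delta]$ and $G'=1$ on $[2\delta,\infty)$. Define
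\[ \phi=G(h^\alpha-\psi)\ \text{ on }B(y,\tfrac12),\qquad\phi=0\ \text{ elsewhere}. \]
Since $h\le d_y$, we have $0\le\phi\le1$, and $\phi$ is supported in the compact set $\ov B(y,\frac14)\cap\{h^\alpha\ge\delta\}$, which misses $F$. The function $\phi$ is Lipschitz, and it is smooth with bounded Hessian on $\RR$. We claim that
\begin{equation}\label{eq:test}
\int_\RR\PP\phi\,d\mu\le1 .
\end{equation}

To prove this, we transplant $\phi$ to $M_i$. Let $U$ be a neighborhood of $\supp\phi$ that satisfies \eqref{eq:offF} and $U\cap M_i\subset B(x_i,2)$ for large $i$. Extend $\phi$ to a Lipschitz function $\ov\phi$ on the ambient space, with values in $[0,1]$ and compact support in $U$.

By Proposition~\ref{Prop:basic}(a), the injectivity radius of $M_i$ is at least $c\rho$. So there is a partition of unity $\{\chi_a\}$ on $M_i$ with uniformly bounded overlap, such that $\supp\chi_a\subset B(p_a,\rho(p_a)/10)$ and $|\nabla^l\chi_a|\le C\rho(p_a)^{-l}$ for $l\le2$. For small $s>0$ and large $i$, set
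\[ \phi_i=\sum_a\chi_a\phi_{i,a},\qquad\phi_{i,a}=\begin{cases}\phi\circ\Phi_i^{-1}&\text{if }\rho(p_a)\ge s,\\ \text{the constant }\ov\phi(p_a)&\text{if }\rho(p_a)<s,\end{cases} \]
where $\phi\circ\Phi_i^{-1}$ is extended by zero outside $B(x_i,2)$. Then $0\le\phi_i\le1$ and $\supp\phi_i\subset U$, and $\phi_i=\phi\circ\Phi_i^{-1}$ on $\{\rho>2s\}$.

On $\supp\chi_a$ we have, for large $i$,
\[ |\phi_{i,a}-\ov\phi|\le C\rho,\qquad|\nabla\phi_{i,a}|+|\nabla^2\phi_{i,a}|\le C, \]
where $C$ may depend on $\phi$, but not on $s$ or $i$. At a point $p$ we can write $\nabla^2\phi_i=\sum_a\nabla^2\big(\chi_a(\phi_{i,a}-\ov\phi(p))\big)$. It follows that $|\nabla^2\phi_i|\le C\rho^{-1}$ everywhere.

Let $\zeta:\IR\to[0,1]$ be continuous, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. By \eqref{eq:adm} and \eqref{eq:norm},
\[ 1\ge\int\PP\phi_i\,d\mu_i\ge\int\zeta(\rho/s)\,\PP\phi_i\,d\mu_i-Cs^{\gamma-1}\int_U\rho^{-\gamma}d\mu_i . \]
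Let first $i\to\infty$ and then $s\to0$. The last term disappears, by \eqref{eq:offF} and because $\gamma>1$. Since $\PP\phi$ is bounded and $\mu(\RR\cap\supp\phi)<\infty$, we obtain \eqref{eq:test}.

Now define $h_0$ by $h_0^{-\gamma}=2C_1$. On $B(y,\frac12)\cap\RR$, \eqref{eq:model} gives
\[ \PP\phi\ge G'\cdot(h^{-\gamma}-C_1)\ge\tfrac12G'\cdot h^{-\gamma}-C_1\chi_{\ov B(y,1/4)\cap\{h\ge h_0\}} . \]
So \eqref{eq:test} implies
\[ \frac12\int_{B(y,1/8)\cap\RR\cap\{h^\alpha\ge2\delta\}}h^{-\gamma}d\mu\le1+C_1\,\mu\big(\ov B(y,\tfrac14)\cap\{h\ge h_0\}\cap\RR\big). \]
The right-hand side is finite by Step~2 and does not depend on $\delta$. Letting $\delta\to0$ completes Step~3.

\medskip
\emph{Step 4. The contradiction.}

For small $\lambda>0$, let $\{y_j\}$ be a maximal $\lambda/2$-separated subset of $F_1$, and choose $y^i_j\in M_i$ with $y_j^i\to y_j$. For large $i$, the overlap of the balls $B(y^i_j,2\lambda)$ is bounded in terms of $n$ and $A$. We apply \eqref{eq:offF} to $Z=\ov B(x,1)\setminus\bigcup_jB(y_j,\frac34\lambda)$ and \eqref{eq:minimal} to the balls $B(y_j^i,\lambda)$. This gives
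\[ i\le C_\lambda+i\lambda^{-\gamma}\sum_j\Big(\mu_i\big(B(y_j^i,2\lambda)\cap\{\rho\ge\sigma\lambda\}\big)+\lambda^2\xi_i\big(B(y_j^i,2\lambda)\big)\Big), \]
with $C_\lambda$ independent of $i$. Let $Z_\lambda=\{d(\cdot,F_1)\le2\lambda\}\cap\{\rho\ge\sigma\lambda\}$, a compact subset of $\RR'$. Dividing by $i$ and passing to the limit, we get
\[ 1\le C\lambda^{-\gamma}\mu(Z_\lambda)+C\lambda^{2-\gamma},\qquad C=C(n,A). \]
On $Z_\lambda$ we have $0<h\le2\lambda$. By Step~3, $h^{-\gamma}$ is $\mu$-integrable on the regular part of a fixed neighborhood of $F_1$. Hence
\[ \lambda^{-\gamma}\mu(Z_\lambda)\le2^\gamma\int_{Z_\lambda}h^{-\gamma}d\mu\longrightarrow0\qquad\text{as }\lambda\to0 . \]
This is a contradiction, and Proposition~\ref{Prop:dual} is proved. \qed

\subsection{Construction of the conformal factor}

\begin{proof}[Proof of Theorem~\ref{Thm:conf}]
Let $\Lambda=2\Lambda_0$. We first find $v\in C^\infty(M)$ with
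\begin{equation}\label{eq:v}
|v|<\Lambda,\qquad\PP v>\rho^{-\gamma}-\Lambda .
\end{equation}
If there is no such $v$, then the convex cone $\{(w,v):v\in C^\infty,\ w\le\PP v\}$ in $C^0(M)\times C^0(M)$ is disjoint from the open convex set $\{(w,v):w>\rho^{-\gamma}-\Lambda,\ |v|<\Lambda\}$. By the Hahn--Banach theorem, there are signed measures $\mu$ and $\ell$, not both zero, such that $\int w\,d\mu-\int v\,d\ell$ is non-positive on the first set and non-negative on the second. The first property shows that $\mu\ge0$ and that $(\mu,|\ell|)$ is admissible. The second shows that
\[ \int_M\rho^{-\gamma}d\mu\ge\Lambda\big(\mu(M)+|\ell|(M)\big). \]
This contradicts Proposition~\ref{Prop:dual}, so \eqref{eq:v} can be solved.

Choose $\kappa=\kappa(\eps,\Lambda)\in(0,1)$ so small that $w=1-\kappa v$ lies in $[\frac12,2]$ and $|\log w|\le\eps$. For $\td g=w^{2/(n-2)}g$, the conformal transformation formula reads
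\[ \Ric_{\td g}=\Ric_g-\frac{(n-2)\nabla^2w+(\triangle w)g}{(n-2)w}+\frac{n-1}{n-2}\,\frac{dw\otimes dw}{w^2}. \]
By Proposition~\ref{Prop:basic}(b) and \eqref{eq:v},
\[ \Ric_{\td g}\ge\Big(-C\rho^{-1}+\frac{\kappa}{2(n-2)}\rho^{-\gamma}-C\Big)g . \]
Since $\gamma>1$, the coefficient is bounded below in terms of $n$, $A$ and $\eps$.
\end{proof}

\section{Measures on the high curvature region}\label{sec:meas}

\subsection{Statement of the results}
A \emph{dyadic} number is an integer power of $2$.

\begin{Proposition}[Existence of measures]\label{Prop:meas}
There are $L<\infty$ and $0<r_0<(20L)^{-1}$ with the following property. For every flow in $\FF$, every $x\in M$ and every $r\le r_0$, there are countably many measures $m_j$ on $M$, with sum $m$, such that:
\begin{enumerate}[label=(\alph*)]
\item $m(M)\le Lr^{n-4}$, and $m_j(B(q,s))\le s^{n-4}$ for all $j$, $q$ and $s>0$.
\item For almost every $p\in B(x,2r)$ there are an index $j$ and a dyadic $s\le\rho_r(p)$ with $m_j(B(p,Ls))\ge L^{-1}s^{n-4}$.
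\item For every $p\in B(x,r)$ we have $m\big(B(p,3L\rho_r(p))\big)\ge C^{-1}\rho_r(p)^{n-4}$.
\end{enumerate}
\end{Proposition}

\begin{Proposition}[Curvature and entropy drop]\label{Prop:drop}
For any $\eta>0$ and $L<\infty$ there is an $N<\infty$ with the following property. Consider a flow in $\FF$, a point $p$ and a scale $s\le\rho(p)$. Let $m$ be a measure with $m(B(q,s'))\le(s')^{n-4}$ for all balls, and with $m(B(p,Ls))\ge L^{-1}s^{n-4}$. Then
\[ |{\Rm}|^2(p)\le\eta\sup_{B(p,s/2)}|{\Rm}|^2+Ns^{-n}\int_{B(p,Ls)}\big(s^2+\Theta(y,s)-\Theta(y,s/N)\big)\,dm(y). \]
\end{Proposition}

\subsection{Construction of the measures}

\begin{Lemma}[Symmetry implies regularity]\label{Lem:reg}
There is an $\eta_0\in(0,\frac1{10})$ with the following property. Consider a flow in $\FF$ and a metric $\td g=e^{2u}g$ with $|u|\le\eta_0$. Let $s\le\eta_0$ and $p\in B(y,s)$, where balls and distances are taken with respect to $\td g$, while $\rho$ still refers to $g$. Then $\rho(p)\ge\eta_0s$ in each of the following cases.
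\begin{enumerate}[label=(\alph*)]
\item $B(y,2s)$ is $(n-3,\eta_0)$-symmetric.
\item $B(y,2s)$ and $B(y,s)$ are $(n-4,\eta_0)$-symmetric, and $p$ has distance at least $s/200$ from the approximate spine of $B(y,s)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Otherwise, take counterexamples with $\eta_0\to0$ and rescale so that $s=1$. The metrics $g$ and $\td g$ have the same limit $X$, and we obtain a singular point $p\in\ov B(y,1)$. The balls that were almost symmetric converge to balls about the vertices of cones with the corresponding symmetry. In case (a) this contradicts Lemma~\ref{Lem:dim}. In case (b), the dilations of $B(y,2)$ show that $p$ is a limit of singular points of $B(y,1)$. By Lemma~\ref{Lem:dim}, these points lie on the spine of $B(y,1)$. But $p$ has positive distance from this spine.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:meas}]
Let $\td g$ be given by Theorem~\ref{Thm:conf} with $\eps=\eta_0$. Put $\eta=\eta_0/2$, and choose $\delta\le\eta_0$ as in Theorem~\ref{Thm:neck}, with $\mathrm v$ given by Proposition~\ref{Prop:basic}(a). If $r_0$ is small, then Theorem~\ref{Thm:neck} applies to $r^{-2}\td g$. We apply it to a bounded number of $\td g$-balls of radius $r$ that cover $B(x,2r)$, and scale back. Then $r_a,r_b\le r$ and $\sum r_a^{n-4}+\sum r_b^{n-4}\le Cr^{n-4}$. We discard empty necks, so that $r_y\le4r_a$ for $y\in\CC_a$. In the proof of (a) and (b), balls and distances refer to $\td g$. This only affects constants.

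Our family consists of the measures
\[ m_b=r_b^{-4}dg|_{B(x_b,r_b)},\qquad m_a=r_a^{-4}dg|_{B(x_a,r_a)}, \]
\[ m_a'=\sum_{y\in\CC_a\cap B(x_a,3r_a/2)}r_y^{-4}dg|_{B(y,\tau_n^2r_y)}, \]
all divided by one large constant at the end.

Assertion (a) is clear for $m_a$ and $m_b$. To bound $m_a'(B(q,s))$, assume first that $s\le r_a/100$. The terms with $r_y\ge s$ have disjoint supports, so they contribute at most $Cs^{-4}|B(q,s)|\le Cs^{n-4}$. The other contributing terms have $y\in B(q,2s)$. If $y_0$ is one of these centers, then they all lie in $B(y_0,4s)$, and by Theorem~\ref{Thm:neck}(d) they contribute at most $Cs^{n-4}$. By covering $B(x_a,2r_a)$, we now get $m_a'(M)\le Cr_a^{n-4}$. This settles the case $s>r_a/100$, as well as the bound on the total mass.

We turn to (b). If $p\in B(x_b,r_b)$, then $\rho(p)\ge\eta_0r_b$ by Lemma~\ref{Lem:reg}(a). We use $m_b$ and the dyadic $s\in(\eta_0r_b/2,\eta_0r_b]$. Next let $p\in\NN_a\cap B(x_a,r_a)$ and $D=d(p,\CC_a)$. Note that $r_y<d(p,y)$ for all $y\in\CC_a$.

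If $D\ge r_a/100$, then by Theorem~\ref{Thm:neck}(c), (d), Lemma~\ref{Lem:reg}(b) applies to $B(x_a,r_a)$. So $\rho(p)\ge\eta_0r_a$, and we use $m_a$ as before.

If $D<r_a/100$, let $y\in\CC_a$ be closest to $p$. Lemma~\ref{Lem:reg}(b) applies to $B(y,2D)$ and gives $\rho(p)\ge2\eta_0D$. Each $y'\in\CC_a\cap B(y,D)$ has $r_{y'}<2D$, so $B(y',\tau_n^2r_{y'})\subset B(p,3D)$. By Theorem~\ref{Thm:neck}(d), we get $m_a'(B(p,3D))\ge cD^{n-4}$. We use $m'_a$ and the dyadic $s\in(\eta_0D,2\eta_0D]$. This proves (b) for large $L$. We now decrease $r_0$ so that $r_0<(20L)^{-1}$.

For (c), write $\varrho=\rho_r(p)$, and apply (b) at almost every point of $B(p,\varrho/2)$. By the Vitali covering lemma, we obtain disjoint balls $B(q_l,Ls_l)\subset B(p,3L\varrho)$, with $s_l\le2\varrho$ and $m(B(q_l,Ls_l))\ge L^{-1}s_l^{n-4}$, whose fivefold enlargements cover almost all of $B(p,\varrho/2)$. Then $\sum s_l^n\ge c\varrho^n$, and so $\sum s_l^{n-4}\ge c'\varrho^{n-4}$.
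\end{proof}

\subsection{Bounding the curvature by the entropy drop}
We use the identity
\begin{equation}\label{eq:ell}
\triangle\Rm=\Rm*\Rm+\,\nabla^2\Ric,
\end{equation}
in which the last term stands for a linear combination of components of $\nabla^2\Ric$.

\begin{proof}[Proof of Proposition~\ref{Prop:drop}]
Suppose that the assertion fails for $N=i$, with scales $r_i$, points $p_i$ and measures $m_i$. Rescale so that the scale becomes $1$, multiplying $m_i$ by $r_i^{4-n}$. Put $a_i=|{\Rm}|(p_i)\le1$ and $e_i(y)=\Theta(y,1)-\Theta(y,1/i)$. Then
\[ a_i^2>\eta\sup_{B(p_i,1/2)}|{\Rm}|^2+i\int_{B(p_i,L)}(r_i^2+e_i)\,dm_i . \]
In particular, $r_i/a_i\to0$. So we have a blow-up sequence, and we pass to a limit $(X,p)$. The ball $\Omega=B(p,\frac14)$ is relatively compact in $\RR$.

The tensors $a_i^{-1}\Rm$ are bounded on $B(p_i,\frac12)$. By \eqref{eq:ell}, \eqref{eq:Ricsmall} and elliptic estimates, they subconverge smoothly on $\Omega$ to a field $S$ of algebraic curvature tensors. It satisfies $|S|(p)=1$, and its Ricci contraction vanishes. Since $|\partial_t\Rm|\le Cr_i$ by \eqref{eq:Ricsmall}, the tensors $a_i^{-1}\Rm(\cdot,-\tau)$ also converge to $S$, uniformly for small $\tau$.

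Let $F_i=\{y\in B(p_i,L):e_i(y)\le2La_i^2/i\}$. By Chebyshev's inequality, $m_i(F_i)\ge1/2L$. After passing to a subsequence, $\ov{F_i}$ converges to a compact set $F\subset X$. The restrictions of $m_i$ to $F_i$ subconverge to a nonzero measure on $F$ that gives every $s'$-ball mass at most $(s')^{n-4}$. Hence $\HH^{n-4}(F)>0$.

Let $y\in F$, and choose $y_i\in F_i$ with $y_i\to y$. By Lemma~\ref{Lem:cone}, $y$ is a cone point, and along a subsequence $\nabla f_{y_i}\to\nabla d_y^2/4\tau$. Fix a nontrivial compact interval $I\subset(0,\tau_\Omega)$ of sufficiently small $\tau$. By \eqref{eq:entropy}, Proposition~\ref{Prop:basic}(c) and \eqref{eq:Ricsmall}, the tensors
\[ H_i=a_i^{-1}\Big(\nabla^2f_{y_i}-\frac{g_{-\tau}}{2\tau}\Big) \]
satisfy
\[ \int_I\int_\Omega|H_i|^2\le Ca_i^{-2}\big(e_i(y_i)+r_i^2\big)\longrightarrow0 . \]
The Ricci identity for $g_{-\tau}$ gives
\[ (\nabla_{V}H_i)(W,\cdot)-(\nabla_{W}H_i)(V,\cdot)=\pm a_i^{-1}\Rm(V,W,\cdot,\nabla f_{y_i}). \]
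The left-hand side tends to zero in the sense of distributions. Therefore $S(\cdot,\cdot,\cdot,\nabla d_y^2)=0$ on $\Omega$, for every $y\in F$.

Apply Lemma~\ref{Lem:split} to $F$. By part (a) of that lemma, $z$ embeds $F$ isometrically into $\IR^k$, so $k\ge n-4$. By part (c), $S$ annihilates the vectors $\nabla z_j$ and $\nabla h^2$. These span at least $n-3$ dimensions on a dense subset of $\Omega$. This is clear if $k\ge n-3$. If $k=n-4$, then $\triangle h^2=8$, so $\{h>0\}$ is dense, and there $\nabla h^2$ is nonzero and orthogonal to the $\nabla z_j$.

At such points, $S$ reduces to an algebraic curvature tensor with zero Ricci contraction on a space of dimension at most $3$, so it vanishes. Hence $S\equiv0$, which contradicts $|S|(p)=1$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The curvature bounds}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
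We may assume that the flow is in $\FF$ and that $t=0$. By a covering argument, we may also assume that $r\le r_0$. Fix $r$. For $x\in M$, let $m_j$ and $m$ be given by Proposition~\ref{Prop:meas}. Sums over $s$ will run over dyadic $s\le r$.

\medskip
\emph{The volume bound.} By Fubini's theorem, $\int_Mm(B(p,Ls))\,dg(p)\le Cs^nr^{n-4}$. So the set of points $p$ with $m(B(p,Ls))\ge L^{-1}s^{n-4}$ has volume at most $Cs^4r^{n-4}$. By Proposition~\ref{Prop:meas}(b), almost every $p\in B(x,r)$ with $\rrm(p)<s'r$ lies in one of these sets for some $s<s'r$. Summing over these $s$ gives the bound $C(s')^4r^n$, which is assertion (a).

\medskip
\emph{An absorption principle.} For a bounded function $J\ge0$, put
\[ \mathcal AJ(p)=\rho_r(p)^{-n}\int_{B(p,3\rho_r(p)/4)}J\,dg,\qquad\|J\|=\sup_{x\in M}\int_{B(x,r)}J\,dg<\infty . \]
On the ball $B(p,\frac34\rho_r(p))$, the function $\rho_r$ is comparable to $\rho_r(p)$. So by Fubini's theorem, and by covering $B(x,2r)$ with $r$-balls,
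\begin{equation}\label{eq:absorb}
\|\mathcal AJ\|\le C\|J\| .
\end{equation}

\medskip
\emph{The bound on $\Rm$.} Let $J=|{\Rm}|^2$. By \eqref{eq:ell}, Proposition~\ref{Prop:basic}(b) and elliptic estimates,
\[ \sup_{B(p,\rho_r(p)/2)}J\le C\mathcal AJ(p)+C\rho_r(p)^{-2}. \]
Let $\eta\in(0,1)$, let $N$ be given by Proposition~\ref{Prop:drop}, and write
\[ E_s(y)=s^2+\Theta(y,s)-\Theta(y,s/N). \]
For almost every $p\in B(x,r)$, we apply Proposition~\ref{Prop:drop} with the measure $m_j\le m$ and the scale provided by Proposition~\ref{Prop:meas}(b). This gives
\[ J(p)\le C\eta\,\mathcal AJ(p)+C\rho_r(p)^{-2}+N\sum_ss^{-n}\int_{B(p,Ls)}E_s\,dm . \]
Since $\Theta(y,\cdot)$ is monotone with values in $[0,A]$, we have $\sum_sE_s(y)\le C(N)$. So by Fubini's theorem, the integral of the last term with respect to $p$ is at most $C(N)m(M)\le C(N)r^{n-4}$. Using Proposition~\ref{Prop:basic}(d) and \eqref{eq:absorb}, and taking the supremum over $x$, we find
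\[ \|J\|\le C\eta\|J\|+C(N)r^{n-4}, \]
where $C$ does not depend on $\eta$. Choosing $\eta=1/2C$ gives $\|J\|\le Cr^{n-4}$.

\medskip
\emph{The bounds on $\Ric$.} Write $\varrho=\rho_r(p)$ and $\eps_1=\eps_0/4$, and now let
\[ J(p)=\varrho^{-4}\int_{-\eps_1\varrho^2}^0|{\Ric}|^2(p,t)\,dt . \]
The Ricci tensor solves the linear equation $(\partial_t-\triangle)\Ric=\Rm*\Ric$. By Proposition~\ref{Prop:basic}(b), the geometry is bounded at scale $\varrho$ on $B(p,\varrho/2)\times[-\eps_1\varrho^2/4,0]$. So interior parabolic estimates give
\begin{equation}\label{eq:para}
\varrho^{-2}|{\Ric}|^2(p,t)+|\nabla{\Ric}|^2(p,t)\le C\mathcal AJ(p)\qquad\text{for }-\eps_1\varrho^2/8\le t\le0 .
\end{equation}
For $\eta<\eps_1/8$, it follows that
\[ J(p)\le C\eta\,\mathcal AJ(p)+\varrho^{-4}\int_{\eta\varrho^2}^{\eps_1\varrho^2}|{\Ric}|^2(p,-\tau)\,d\tau . \]
If $p\in B(x,r)$ and $\eta\varrho^2\le\tau\le\eps_1\varrho^2$, then Propositions~\ref{Prop:basic}(c) and \ref{Prop:meas}(c) imply
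\[ \int_MK(y,0;p,-\tau)\,dm(y)\ge c(\eta)\varrho^{-4}. \]
On the other hand, from $(\partial_t-\triangle)R=2|{\Ric}|^2$ and $|R|\le1$ we get, for every $y$,
\[ \int_0^1\int_M|{\Ric}|^2K(y,0;\cdot,-\tau)\,dg_{-\tau}\,d\tau\le1 . \]
The measures $dg_{-\tau}$ and $dg_0$ are uniformly comparable. Integrating over $B(x,r)$ and using $m(M)\le Lr^{n-4}$, we therefore obtain
\[ \|J\|\le C\eta\|J\|+C(\eta)r^{n-4}. \]
For small $\eta$ this gives $\|J\|\le Cr^{n-4}$. By \eqref{eq:para} and \eqref{eq:absorb},
\[ \int_{B(x,r)}\big(\rho_r^{-2}|{\Ric}|^2+|\nabla{\Ric}|^2\big)\,dg\le Cr^{n-4}. \]
Since $|{\Ric}|^4\le C\rho_r^{-2}|{\Ric}|^2$, this finishes the proof.
\end{proof}

\subsection{The structure of limits}

\begin{proof}[Proof of Theorem~\ref{Thm:limit}]
After rescaling, the flows lie in $\FF$.

(a) The estimates of Theorem~\ref{Thm:main} pass to $\RR$ by Proposition~\ref{Prop:cpt}(a) and Fatou's lemma. For small $s$, an $sr$-separated subset of $\Sing\cap B(x,r)$ gives rise, for large $i$, to disjoint balls of radius $sr/3$ in $\{\rrm<sr\}\subset M_i$. By Theorem~\ref{Thm:main}(a), it has at most $Cs^{4-n}$ elements. This bounds the Hausdorff measure.

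(b) Apply Theorem~\ref{Thm:conf} with $\eps=1/j$. Along a diagonal subsequence, the distance functions of the conformal metrics converge to metrics $d_j$ on $X$ with $e^{-1/j}d\le d_j\le e^{1/j}d$. Each $(X,d_j)$ is a non-collapsed limit of manifolds with a uniform lower Ricci bound.

(c) If some tangent cone at $p$ is $(n-3)$-symmetric, then Lemma~\ref{Lem:reg}(a), applied in $M_i$, shows that $\rho(p)>0$. Thus $\Sing=\Sing^{n-4}$.

Up to subsequences of scales, the tangent cones of $d$ and of $d_j$ at a point $p$ are $e^{1/j}$-bi-Lipschitz to each other. The set of tangent cones of $d$ at $p$ is compact, and $k$-symmetry is preserved under pointed limits. Two facts follow. First, each $p\in\Sing^k(X,d)$ lies in $\Sing^k(X,d_j)$ for all large $j$. Second, if all tangent cones of $d_j$ at $p$ are $k$-symmetric for all large $j$, then so are those of $d$. Rectifiability and $\HH^k$-null sets are bi-Lipschitz invariant. So (c) follows from Theorem~\ref{Thm:strat}, applied to the countably many spaces $(X,d_j)$.

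(d) At $\HH^{n-4}$-almost every $p\in\Sing$, each tangent cone has the form $\IR^{n-4}\times C(Y)$, and it is not Euclidean. By a diagonal argument, it is the limit of a blow-up sequence. By Lemma~\ref{Lem:dim}, it is smooth and Ricci flat away from the spine, and the spine is singular. Since the regular part is connected, $Y$ is a closed connected $3$-manifold with $\Ric=2$. So $Y=S^3/\Gamma$ with $\Gamma$ nontrivial. The lower volume bound controls the order of $\Gamma$, which leaves finitely many isometry classes. The set of tangent cones at $p$ is connected, so it has only one element.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:finite}]
Let $t\ge T/2$. Put $r^2=T/4$ in case (a) and $r^2=(T-t)/2$ in case (b). Consider the flow $t'\mapsto r^{-2}g_{t+r^2t'}$, $t'\in[-2,0]$. Its scalar curvature is bounded uniformly in $t$, and
\[ \nu[g_{t-2r^2},4r^2]\ge\nu[g_0,2T]>-\infty . \]
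So Theorems~\ref{Thm:main}, \ref{Thm:conf} and \ref{Thm:limit} apply with a uniform $A$. In case (a), the volume of $(M,g_t)$ is bounded. By Proposition~\ref{Prop:basic}(a), $M$ is then covered by a bounded number of $r$-balls, and the local estimates add up to global ones.
\end{proof}

\end{document}
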